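\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\zb}{\bar z}
\newcommand{\s}{\sigma}
\newcommand{\G}{\Gamma}
\newcommand{\q}{\mathbf q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Area}{Area}

\title{The Isotropic Sector of the Two-Dimensional $O(2n+1)$ Sigma Model:\\ Least Area and Calogero--Moser Curves}
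\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linearly full isotropic (superminimal) harmonic maps from compact Riemann surfaces to $S^{2n}$. We first prove that in every positive genus their least area is $4\pi n(n+1)$, and that on a general surface of even genus $g$ it is $\pi(g+2)n(n+1)$. We then classify these maps on an arbitrary two-torus. Maps of area $4\pi d$ exist exactly when $d\ge n(n+1)$, and for every such $d$ they form an irreducible variety of dimension $2d$. Each map is reconstructed from a sheaf on a spectral curve of the $2d$-particle elliptic Calogero--Moser system. This proves the completeness of the Krichever--Nekrasov construction with reducible Fermi curves, once singular curves are admitted.
\end{abstract}

\section{Introduction}

The classical solutions of the $O(N)$ sigma model on a compact Riemann surface $\Sigma$ are the harmonic maps $\q\colon\Sigma\to S^{N-1}$:
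\begin{equation}\label{shrod}
(-\p_z\p_{\zb}+u)\q=0,\qquad (\q,\q)=1,\qquad u=-(\p_z\q,\p_{\zb}\q).
\end{equation}
A solution is \emph{full} if it lies in no hyperplane, and \emph{isotropic} if
\[
(\p_z^i\q,\p_z^j\q)=0,\qquad i+j>0 .
\]
Isotropic solutions are also called superminimal, and in \cite{KN} $w_\infty$-harmonic. They are branched minimal surfaces, and they generalize the instantons of the $O(3)$ model. For a full isotropic solution $N=2n+1$ is odd and the area is $4\pi d$ for an integer $d$, the \emph{degree}. Throughout the paper the solutions are real and untwisted, and $n\ge1$.

In genus zero every solution is isotropic, and the basic questions have been answered. By Calabi \cite{calabi} and Barbosa \cite{barbosa}, full solutions exist exactly for $d\ge n(n+1)/2$. The least area $2\pi n(n+1)$ is attained by the Bor\r{u}vka sphere, given by the spherical harmonics of degree $n$. By Fern\'andez \cite{fer2}, the space of solutions has dimension $2d+n^2$.

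In positive genus, full solutions are known to exist when the degree is large enough \cite{bryant,fer1}. Chi and Mo \cite{chimo,chi} studied their moduli for $n=2$, and found that on a torus the full components of degree $6$ have dimension $12$. The Pl\"ucker formulas, which are sharp in genus zero, give no bound of order $n^2$ in positive genus.

\subsection{The least area}

In Section~\ref{s:area} we prove that a full isotropic solution of genus $g$ satisfies
\begin{alignat*}{2}
\Area&\ge 4\pi n(n+1)&\qquad&\text{if } g\ge1,\\
\Area&\ge \pi (g+2)\,n(n+1)&&\text{if $\Sigma$ has general moduli.}
\end{alignat*}
The first bound is attained in every positive genus, and the second one in every even genus (Theorem~\ref{thm:area}). In particular, \emph{a full isotropic surface of area less than $4\pi n(n+1)$ is a sphere}.

\begin{rem}
For lower bounds on the area of full minimal surfaces without the isotropy assumption, obtained from heat kernel estimates, see \cite{wx}.
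\end{rem}

\subsection{The worldsheet of genus one}

The zero-curvature representation describes the harmonic tori in spheres with the exception of the isotropic ones \cite{hitchin,burstall}. Our main result, Theorem~\ref{thm:main}, settles existence, dimension and irreducibility for this remaining class:

\begin{quote}\itshape
On every two-torus, full isotropic maps to $S^{2n}$ of area $4\pi d$ exist if and only if $d\ge n(n+1)$. Taken up to sign, they form an irreducible complex variety of dimension $2d$. For $n\ge2$ its generic point is an immersion.
\end{quote}

\subsection{Reducible Fermi curves}

Krichever and Nekrasov \cite{KN1,KN} approach \eqref{shrod} through the Fermi curve of the operator $-\p_z\p_{\zb}+u$. In \cite[Section~5]{KN} they construct isotropic solutions from curves with two smooth components. They show that periodicity forces the components to be normalized spectral curves of turning points of the elliptic Calogero--Moser (eCM) system. For $n=1$ they check by a count of parameters that the instantons are recovered. For $n>1$ they leave open which solutions arise and for which numbers of particles.

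We construct the transform in the opposite direction. \emph{The Fermi curve of every full isotropic torus of degree $d$ consists of a $2d$-particle eCM curve and its complex conjugate, and the torus is recovered from Baker--Akhiezer functions on this curve} (Theorem~\ref{thm:direct}). The curves that can occur are cut out by linear conditions, which we solve in Section~\ref{s:curves}. The main difficulty is that singular curves could carry additional components of the moduli space. We exclude this in Section~\ref{s:moduli}.

\begin{rem}
We use several ideas from elsewhere. The degeneration in Section~\ref{s:area} is that of Eisenbud and Harris \cite{eh}. The ruled surface containing the eCM curves of \cite{kr} is due to Treibich and Verdier \cite{tv}. The use of the Fourier--Mukai transform follows the description of the eCM system by Ben-Zvi and Nevins \cite{bzn}. Section~\ref{ss:inverse} is the construction of \cite{KN} in holomorphic form, to which we add the degree, fullness and the absence of branch points.
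\end{rem}

\section{Twistor lifts and the least area}\label{s:area}

\subsection{The twistor lift}

Put
\[
r=2n+1,\qquad m=n(n+1),\qquad V=\BC^{r},
\]
with the standard bilinear form on $V$. We use the following classical facts \cite{calabi,barbosa,ew}.

\begin{enumerate}\itemsep=0pt
\item[$1^0$.] For a full isotropic $\q$ the vectors $\p_{\zb}^j\q$, $j\ge1$, generically span a holomorphic subbundle $W\subset\Sigma\times V$ of rank $n$, with $W^\perp=W\oplus\BC\q$. It satisfies
\begin{equation}\label{W}
(W,W)=0,\qquad \p_zW\subset W^\perp,\qquad \text{the fibers of $W^\perp$ span $V$}.
\end{equation}
Every holomorphic subbundle of rank $n$ satisfying \eqref{W} comes from a unique pair $\pm\q$, and $\deg W=\deg W^\perp=-2d$.
\item[$2^0$.] There is a holomorphic curve $f\colon\Sigma\to\BP(V)$, the \emph{directrix}, which is nondegenerate (lies in no hyperplane) and whose osculating bundles $W_j=\langle f,f',\dots,f^{(j-1)}\rangle$ satisfy $W_n=W$ and $W_j^\perp=W_{r-j}$. It is recovered from $W$ or $W^\perp$ by the rule $W_{j-1}=\{w\in W_j\mid \p_zw\in W_j\}$, valid at generic points for $1<j<r$.
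\end{enumerate}

Since $f$ is nondegenerate, no nonzero constant vector lies in all the fibers of $W^\perp$.

\subsection{Complementary osculating spaces}

In this subsection $f\colon\Sigma\to\BP(V)$ is any nondegenerate holomorphic curve. For a local holomorphic lift put $f_j=f\wedge f'\wedge\dots\wedge f^{(j-1)}$. Let $d_j=-\deg W_j$, and define
\[
b=d_n+d_{n+1},\qquad t(x)=\ord_xf_r-\ord_xf_n-\ord_xf_{n+1}.
\]
The weight $t(x)$ does not depend on the lift, even if the lift has zeros. For a directrix $b=4d$.

\begin{lem}\label{lm:weight} The following statements hold.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $\sum_xt(x)=b+2m(g-1)$.
\item[$(b)$] $0\le t(x)\le b/2-m$ for all $x$.
\item[$(c)$] If $g\ge1$ then $b\ge4m$. If $g\ge2$ and $b=4m$, then $\Sigma$ is hyperelliptic.
\end{enumerate}
\end{lem}

\begin{proof}
The Pl\"ucker formulas read $d_j=jd_1+j(j-1)(g-1)-\sum_x\ord_xf_j$ for nonvanishing lifts, and $d_r=0$. They give $(a)$.

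Near a point $x$ choose a basis $e_0,\dots,e_{2n}$ of $V$ in which the components of $f$ vanish to orders $a_0<\dots<a_{2n}$. Then $\ord_xf_j=\sum_{i<j}(a_i-i)$, and
\[
t(x)+m=\sum_{i=0}^n(a_{n+i}-a_i)=\sum_{i=0}^{n-1}(a_{n+1+i}-a_i)\ge m .
\]
Let $\hat f_j$ denote $f_j$ with its zeros divided out. The expression
\[
\Theta(x,y)=\hat f_n(x)\wedge\hat f_{n+1}(y)
\]
is a section on $\Sigma\times\Sigma$ of the exterior product of two line bundles of degrees $d_n$ and $d_{n+1}$. We have $\hat f_n(x)\propto e_0\wedge\dots\wedge e_{n-1}$. So $\Theta(x,\cdot)$ is the Wronskian of the last $n+1$ components of $f$, divided by the common factor of $f_{n+1}$. It vanishes at $x$ to order exactly $t(x)+m$. The same holds for $\Theta(\cdot,x)$. Hence $t(x)+m\le\min(d_n,d_{n+1})$, which proves $(b)$.

It also follows that $R=\operatorname{div}\Theta-m\cdot\mathrm{diag}$ is an effective divisor. Let $\alpha$ be a holomorphic differential on $\Sigma$ with $\frac i2\int\alpha\wedge\bar\alpha=1$, and put $\beta=\alpha(x)+\alpha(y)$. The closed semipositive form $\frac i2\beta\wedge\bar\beta$ has integral $1$ over each factor of $\Sigma\times\Sigma$ and integral $4$ over the diagonal. Therefore
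\[
0\le\frac i2\int_R\beta\wedge\bar\beta=b-4m .
\]
The divisor $R$ is nonzero, as $R\cdot\mathrm{diag}=b+2m(g-1)>0$. If $b=4m$, then $\beta$ vanishes on $R$ for every $\alpha$. By Abel's theorem the divisors $x+y$ along a component of $R$ are linearly equivalent, so $\Sigma$ has a pencil of degree two.
\end{proof}

\subsection{The area bounds}

\begin{theo}\label{thm:area}
Let $\q\colon\Sigma\to S^{2n}$ be a full isotropic harmonic map, and let $\Sigma$ have genus $g\ge1$.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] The area of $\q$ is at least $4\pi n(n+1)$. This value is attained on $\Sigma$ if and only if $\Sigma$ is elliptic or hyperelliptic.
\item[$(ii)$] For $\Sigma$ in a dense Zariski open subset of the moduli space, depending on $n$, the area of $\q$ is at least $\pi(g+2)n(n+1)$. For even $g$ this value is attained.
\end{enumerate}
\end{theo}

\begin{proof}
Composing the Bor\r{u}vka sphere with a meromorphic function of degree $e$ gives area $2\pi me$. Every $\Sigma$ has a nonconstant function with $e\le\lfloor(g+3)/2\rfloor$. Together with Lemma~\ref{lm:weight}$(c)$, this leaves only the inequality in $(ii)$ for $g\ge2$.

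The curves admitting a solution of degree $d$ form a constructible set. Suppose that it is dense. Let $Y_0$ be a rational curve with $g$ elliptic tails. After a finite base change, there is a smoothing $Y_s$ of $Y_0$ over a disc, with directrices $f$ of solutions of degree $d$ on $Y_s$, $s\ne0$, whose components are meromorphic on the total space.

Fix a tail $Y$ with node $x_0$. After a linear transformation of $V$ depending on $s$, the components of $f$ are regular at the generic point of $Y$ and have linearly independent restrictions to $Y$. Indeed, first clear the poles along $Y$. If a constant linear combination vanishes on $Y$, take it as a component and divide it by $s$. This lowers the order of the Wronskian along $Y$, so the process stops. We obtain a nondegenerate curve $f^Y\colon Y\to\BP(V)$ with invariants $b^Y$ and $t^Y$. By Lemma~\ref{lm:weight},
\begin{equation}\label{tail}
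\sum_{y\ne x_0}t^Y(y)=b^Y-t^Y(x_0)\ge b^Y/2+m\ge3m .
\end{equation}

Near a point $y\ne x_0$ of $Y$ choose a lift holomorphic in $(z,s)$ and not vanishing identically on $Y$. For small $s$ the scalar $f_r$ has exactly $\ord_yf^Y_r$ zeros near $y$. The vectors $f_n$ and $f_{n+1}$ have at most $\ord_yf^Y_n$ and $\ord_yf^Y_{n+1}$ zeros there. So the weights of the points of $Y_s$ near $y$ add up to at least $t^Y(y)$. Since all weights are nonnegative, \eqref{tail} gives
\[
4d+2m(g-1)\ge3mg,
\]
that is, $4d\ge m(g+2)$. The finitely many smaller degrees therefore occur only on a proper closed subset of the moduli space.
\end{proof}

\begin{rem}
For a general surface of odd genus $g\ge3$ the least area lies between $\pi(g+2)m$ and $\pi(g+3)m$. We do not determine it.
\end{rem}

\section{Calogero--Moser curves with a multiple point}\label{s:curves}

From now on $\Sigma$ is an elliptic curve.

\subsection{The surface of Floquet multipliers}

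Let $J=\operatorname{Pic}^0\Sigma$, and let $\cP$ be the normalized Poincar\'e bundle on $\Sigma\times J$. Let $X$ be the algebraic surface of line bundles on $\Sigma$ with a holomorphic connection. Monodromy identifies $X$ analytically with the space $\BC^\times\times\BC^\times$ of Floquet multipliers. In particular $X$ contains no complete curves.

The projection $X\to J$ is an affine line bundle. It completes to a ruled surface $\pi\colon\bar X=X\cup D_\infty\to J$, with $D_\infty^2=0$ and canonical divisor $-2D_\infty$ \cite{tv}. The universal connection $\p_z$ on $\pi^*\cP$ has a simple pole along $D_\infty$. We write $o\in X$ for the trivial connection, $F$ for the fiber of $\pi$ through $o$, and $P=F\cap D_\infty$. Passing to the dual connection is an involution $\s$. It has four fixed points in $X$ and acts as $-1$ in local coordinates at each of them.

Let $\alpha$ be the flat coordinate on $J$, and let $\theta$ be the Weierstrass sigma function. In a suitable affine coordinate $p$ on the fibers we have $\s(p,\alpha)=(-p,-\alpha)$, and the sections of $\cO(ND_\infty+F)$ are
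\begin{equation}\label{Delta}
\Delta(p,\alpha)=\theta(\alpha+\p_p)H(p),\qquad H\in\BC[p],\quad\deg H\le N .
\end{equation}
For $\deg H=N$ their zero sets are the spectral curves of the $N$-particle eCM system \cite{dp,KN}.

Such a curve $C$ does not contain $D_\infty$, and $C\cdot D_\infty=1$. Every component of $C$ must meet $D_\infty$. So \emph{$C$ is reduced and irreducible, and it meets $D_\infty$ transversally at the smooth point $P$}. By adjunction its arithmetic genus is $N$.

\subsection{The linear system}

The turning points with $N=2e$ correspond to even polynomials $H$ of degree $2e$, that is, to odd functions $\Delta$. We call $e$ the \emph{level} of $\Delta$. Two curves of levels $e$ and $e'$ have intersection number $2e+2e'$. Let $\cT_{n,d}$ be the space of odd $\Delta$ of level at most $d$ which vanish at $o$ to order at least $r=2n+1$.

\begin{lem}\label{lm:linear}
We have $\cT_{n,d}=0$ for $d<m$, and $\dim\cT_{n,d}=d-m+1$ for $d\ge m$. Any two elements $\Delta_m$ and $\Delta_{m+1}$ of levels $m$ and $m+1$ have multiplicity exactly $r$ at $o$. After blowing up $o$, their curves meet only at $P$.
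\end{lem}

\begin{proof}
For a given $n$, the vanishing statement implies the others. Indeed, vanishing to order $r$ imposes $2+4+\dots+2n=m$ conditions on the $d+1$ coefficients of $H$, while each new level raises the dimension by at most one. This gives the dimension. The curves of $\Delta_m$ and $\Delta_{m+1}$ have intersection number $4m+2=r^2+1$. The point $P$ contributes at least $1$ and the point $o$ at least $r^2$, so there is no room for anything else.

We prove the vanishing by induction, starting from the empty case $n=0$. Let $\Delta$ have level $e$ and multiplicity at least $r+2$. It is not proportional to $\Delta_m$, so
\[
2e+2m\ge1+r(r+2)=4(n+1)^2 .
\]
Hence $e\ge(n+1)(n+2)$.
\end{proof}

For $d\ge m$ the curves of level exactly $d$ in $\cT_{n,d}$ thus form an affine space $\cB$ of dimension
\[
h=d-m .
\]
For $C\in\cB$ let $\G$ be its strict transform under the blow-up of $o$. Let $E$ be the divisor cut on $\G$ by the exceptional curve. The involution $\s$ fixes the exceptional curve pointwise.

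\begin{lem}\label{lm:generic}
For generic $C\in\cB$ we have $\deg E=r$, and $\G$ has arithmetic genus $2h+n$. The map $\varpi\colon\G\to\G_0=\G/\s$ is a double cover of a smooth curve of genus $h$, with ramification divisor $E+P$. If $d>m$, then $\G$ is smooth.
\end{lem}

\begin{proof}
By Lemma~\ref{lm:linear} the multiplicity at $o$ is $r$. So $\G$ has arithmetic genus $2d-nr=2h+n$.

If $d>m$, the linear system on the blow-up has no base points off $D_\infty$. By Bertini's theorem $\G$ is smooth, is transverse to the exceptional curve, and misses the other three fixed points in $X$. The Riemann--Hurwitz formula gives the genus of $\G_0$.

If $d=m$, take $\Delta_{m+2}\in\cT_{n,m+2}$ of level $m+2$. The invariant function $\xi=\Delta_{m+2}/\Delta_{m+1}$ is regular on $\G\setminus P$ and has a pole of order at most two at $P$. It is nonconstant on $\G$, since the curve of $\Delta_{m+2}-c\Delta_{m+1}$ is irreducible. Hence $\G\setminus P$ has an equation $y^2=Q(\xi)$ with $\deg Q=r$, and $\s$ changes the sign of $y$. The fixed scheme $\{y=0\}$ has length $r$ and contains $E$, so it equals $E$.
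\end{proof}

\section{The spectral transform}

Let $\cM_{n,d}$ be the variety of subbundles $W$ of degree $-2d$ satisfying \eqref{W}. It is locally closed in the space of holomorphic maps from $\Sigma$ to the isotropic Grassmannian. For a sheaf $\cF$ on a curve mapping to $J$ and for $z\in\Sigma$, put $\cF_z=\cF\otimes\pi^*\cP_z^{-1}$. The sections of $\cF_z$ are Baker--Akhiezer functions with an exponential singularity at $P$.

\subsection{From solutions to curves}

\begin{theo}\label{thm:direct}
Every $W\in\cM_{n,d}$ determines a curve $C\in\cB$, a torsion-free sheaf $\cF$ of rank one on $C$, and a surjection $\ev\colon\cF\to V\otimes\cO_o$ onto the skyscraper sheaf at $o$, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] For all $z$ we have $H^1(C,\cF_z)=0$, and $\ev$ maps $H^0(C,\cF_z)$ isomorphically onto $W^\perp_z$.
\item[$(ii)$] On $C\setminus P$ the sheaf $\cF'=\ker\ev$ is isomorphic to $\s^*\mathcal Hom(\cF,\omega_C)$.
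\item[$(iii)$] The set of multipliers of the Bloch solutions of $(-\p_z\p_{\zb}+u)\psi=0$ is the union of $C\setminus P$ and its complex conjugate.
\end{enumerate}
\end{theo}

\begin{proof}
For $L\in J$, a nonzero section of $V\otimes L$ exists only if $L$ is trivial, and then it is constant. Hence $H^0(W^\perp\otimes L)=0$ for all $L$. So the spaces $H^1(W\otimes L)$ and $H^1(W^\perp\otimes L)$ form vector bundles $\widehat W$ and $\widehat W^\perp$ of rank $2d$ on $J$. The line bundle $W^\perp/W$ is trivialized by $\q$. Therefore the natural map $\iota\colon\widehat W\to\widehat W^\perp$ is injective, with cokernel of length one at the origin.

The operator $\p_z\colon W\to W^\perp$, twisted by the universal connection, induces a map $\pi^*\widehat W\to\pi^*\widehat W^\perp$ on $X$. It is affine in $p$, with linear part proportional to $\iota$. So it extends to an exact sequence on $\bar X$, which defines $\cF$:
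\begin{equation}\label{resol}
0\longrightarrow\pi^*\widehat W(-D_\infty)\xrightarrow{\ \p_z\ }\pi^*\widehat W^\perp\longrightarrow\cF\longrightarrow0 .
\end{equation}
The determinant $\Delta$ of the first map is a section of $\cO(2dD_\infty+F)$. Up to a constant its leading term is $\theta(\alpha)p^{2d}$. Its zero set $C$ is reduced and irreducible, so $\cF$ is torsion-free of rank one on $C$.

Consider the exact sequence of complexes on $\Sigma$, in degrees $0$ and $1$ and with differential $\p_z$:
\[
0\to[W\to W^\perp]\to[V\to V]\to[V/W\to V/W^\perp]\to0 .
\]
Twist it by the universal connection and take direct images on $X$.
\begin{itemize}\itemsep=0pt
\item The first complex gives only $\cF$, in degree two.
\item The second gives only $V\otimes\cO_o$, in degree two. Indeed, a nontrivial local system of rank one on $\Sigma$ has no cohomology. Near $o$, Fourier series reduce the complex to the Koszul complex of two coordinates on $X$.
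\item We have $V/W=(W^\perp)^*$ and $V/W^\perp=W^*$. By Serre duality the third complex gives, up to sign, the transpose of the map in \eqref{resol}, pulled back by $\s$. Its only cohomology is $\s^*\mathcal Ext^1(\cF,\cO_X)$, in degree one.
\end{itemize}
The long exact sequence is therefore
\[
0\longrightarrow\s^*\mathcal Ext^1(\cF,\cO_X)\longrightarrow\cF|_X\xrightarrow{\ \ev\ }V\otimes\cO_o\longrightarrow0 .
\]
The canonical bundle of $X$ is trivial, so this proves $(ii)$. It also shows that $\s(C)=C$. Then $\Delta$ is odd, because its leading term is odd. The matrix in \eqref{resol} has corank at least $r$ at $o$, so $\Delta$ vanishes there to order at least $r$. Thus $C\in\cB$.

The first term of \eqref{resol} has no cohomology on the fibers of $\pi$. Hence $H^i(C,\cF_z)=H^i(J,\widehat W^\perp\otimes\cP_z^{-1})$. By the inversion theorem for the Fourier--Mukai transform \cite{mukai}, this is $W_z^\perp$ for $i=0$ and zero for $i=1$. The map $\ev$ is induced by the transform of the inclusion $W^\perp\subset V$, so inversion returns this inclusion. This proves $(i)$.

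We turn to $(iii)$. By the description of the third complex, $w\in X$ lies on $C$ exactly when there is a smooth $V$-valued function $v$ with multipliers $w$, not everywhere in $W$, such that
\begin{equation}\label{v}
\p_{\zb}v\in W,\qquad \p_zv\in W^\perp .
\end{equation}
Given such a $v$, put $\psi=(v,\q)$. Then $\p_{\zb}\psi=(v,\p_{\zb}\q)$ and $\p_z\p_{\zb}\psi=u\psi$. If $\psi$ vanished identically, $v$ would be orthogonal to all $\p_{\zb}^j\q$, $j\ge0$, and would lie in $W$. So $\psi$ and $\bar\psi$ are Bloch solutions with multipliers $w$ and $\bar w$.

Conversely, let $\psi$ be a Bloch solution with multipliers $w\ne o$. The form $(\p_z\psi)\q\,dz+\psi\,\p_{\zb}\q\,d\zb$ is closed, so it equals $dv$ for a function $v$ with multipliers $w$. Both $v$ and $v'=\overline{\psi\q-v}$ satisfy \eqref{v}. They cannot both lie in $W$, since $\psi=(v+\bar v',\q)$. Hence $w\in C$ or $\bar w\in C$.
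\end{proof}

\begin{lem}\label{lm:inj}
The curve $C$ and the isomorphism class of the pair $\cF'\subset\cF$ determine $W$ up to $SO(V)$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:direct}$(i)$ they determine $W^\perp$ up to $GL(V)$. Let $G\in GL(V)$ carry $W^\perp$ to $\widetilde W^\perp$, with $\widetilde W\in\cM_{n,d}$. Then $G$ carries the directrix $f$ to the directrix of $\widetilde W$, and the osculating hyperplane $f^\perp$ to $(Gf)^\perp$. So every $f(z)$ is an eigenvector of $G^tG$. As $f$ is irreducible and nondegenerate, $G^tG$ is a scalar. Since $r$ is odd, $G\in\BC^\times\cdot SO(V)$.
\end{proof}

\subsection{From curves to solutions}\label{ss:inverse}

Let $\G$ be as in Lemma~\ref{lm:generic}, and let $B$ be the branch divisor of $\varpi$. Denote by $\Pi$ the variety of line bundles $\cL$ on $\G$ with $\Nm\cL=\omega_{\G_0}(B)$. It has dimension $h+n$, and its points satisfy
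\begin{equation}\label{adm}
\cL\otimes\s^*\cL\simeq\omega_\G(E+P),\qquad\deg\cL=2h+2n,\qquad\chi(\cL)=n+1 .
\end{equation}
For smooth $\G$ these are the classes of the admissible divisors of \cite{KN}. The bundle $\Nm\pi^*\cP_z$ lies in the finite kernel of $\varpi^*$ and is trivial for $z=0$. So it is always trivial, and $\cL\mapsto\cL_z$ is an action of $\Sigma$ on $\Pi$.

\begin{lem}\label{lm:inverse}
If $d\ge m$, then $\cM_{n,d}$ is nonempty. For $n\ge2$ it contains an immersion.
\end{lem}

\begin{proof}
The bundles $\cL(-E)$ and $\cL(P-E)$ have degrees $2h-1$ and $2h$. The loci in $\Pi$ where they have a section are of dimension at most $h-1$ and $h$, respectively. For $h=0$ this is clear from the degrees. For $h>0$ the norm maps the effective divisors in question, with finite fibers, to a fixed nonspecial linear system on $\G_0$. The orbits of $\Sigma$ have dimension at most one. So for generic $\cL$ and \emph{all} $z$,
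\[
H^0(\cL_z(-E))=0,\qquad\text{and for $n\ge2$ also}\quad H^0(\cL_z(P-E))=0 .
\]
By \eqref{adm} and Serre duality, $H^1(\cL_z(-P))=0$, and for $n\ge2$ also $H^1(\cL_z(-2P))=0$.

The spaces $H^0(\cL_z(jP))$, $j\ge-1$, thus form vector bundles $U_j$ of rank $n+1+j$ on $\Sigma$. They are Fourier--Mukai transforms of bundles of rank $2d$ on $J$, so $\deg U_j=-2d$. The divisor $E$ maps to the point $o$. Restriction to $E$ therefore gives maps $\ev$ from the $U_j$ to the fixed space $V=H^0(\cL|_E)$ of dimension $r$. They embed $U_{-1}\subset U_0$ as subbundles.

Using \eqref{adm}, define $(\phi,\phi')=\res_E\,\phi\cdot\s^*\phi'$ on $V$. This form is nondegenerate by local duality. It is symmetric because $\s$ acts trivially on the scheme $E$. For $\phi\in U_{-1}$ and $\phi'\in U_0$ the product $\phi\cdot\s^*\phi'$ is a global section of $\omega_\G(E)$, so its total residue vanishes. Hence $W=U_{-1}$ is isotropic and $W^\perp=U_0$.

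The universal connection is trivial at $o$ and has a simple pole at $P$. It gives operators $\p_z\colon U_j\to U_{j+1}$ which commute with $\ev$ and raise the order of the pole at $P$ by exactly one. In particular $\p_zW\subset W^\perp$. The derivatives of $U_0$ generate all the $U_j$, and $\ev\colon U_j\to V$ is onto for large $j$. So the fibers of $W^\perp$ span $V$, and $W\in\cM_{n,d}$.

Finally, let $n\ge2$. For every $z$ there is a local section $\phi$ of $W$ with $\phi(z)\notin H^0(\cL_z(-2P))$. Then $\p_z\phi\notin W$ at $z$. So $(\phi,\p_z\q)=-(\p_z\phi,\q)\ne0$, and $z$ is not a branch point.
\end{proof}

\section{The moduli space}\label{s:moduli}

\subsection{Two dimension estimates}

\begin{lem}\label{lm:lower}
Every component of $\cM_{n,d}$ has dimension at least $2d$.
\end{lem}

\begin{proof}
The tangent bundle of the isotropic Grassmannian pulls back to an extension of $\Lambda^2W^*$ by $\mathcal Hom(W,W^\perp/W)\simeq W^*$. So near $W$ the space of all holomorphic maps has dimension at least $\chi(\Lambda^2W^*)+2d$. A section of $\Lambda^2W$ is a constant tensor whose image lies in all the fibers of $W$, so it is zero. Hence $H^1(\Lambda^2W^*)=0$. The condition $\p_zW\subset W^\perp$ is therefore the vanishing of a section of a vector bundle with fiber $H^0(\Lambda^2W^*)$, of rank $\chi(\Lambda^2W^*)$.
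\end{proof}

For $C\in\cB$ let $\widetilde C$ be its normalization. Write $\tilde g$ for the genus of $\widetilde C$ and $\tilde h$ for the genus of $\widetilde C/\s$. A tangent vector to $\cB$ at $C$ is an element $\dot\Delta\in\cT_{n,d-1}$. The form $(\dot\Delta/\Delta)\,dp\wedge d\alpha$ has no pole along $D_\infty$, so its residue
\begin{equation}\label{dif}
\dot\Delta\,d\alpha/\p_p\Delta
\end{equation}
is a section of $\omega_C$. It is $\s$-invariant, and it is nonzero if $\dot\Delta\ne0$.

\begin{lem}\label{lm:base}
Let $\cB'\subset\cB$ be an irreducible subvariety and let $C$ be its generic member. Then $\dim\cB'\le\tilde h$.
\end{lem}

\begin{proof}
Near a generic point the family has a simultaneous normalization. A tangent vector to $\cB'$ then gives a holomorphic normal vector field along $\widetilde C\setminus P\to X$. Its contraction with $dp\wedge d\alpha$ is, up to sign, the differential \eqref{dif}. So this differential is holomorphic on $\widetilde C$, and it descends to $\widetilde C/\s$.
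\end{proof}

\subsection{Self-dual lattices at the singular points}

Fix $C\in\cB$. Let $O$ be the product of the completed local rings at its singular points, and let $\mathfrak m\subset O$ be the maximal ideal of $o$. Let $A$ be the normalization of $O$ and $K$ its total ring of fractions. Then
\[
\delta:=\dim A/O=2d-\tilde g .
\]
A \emph{lattice} is a finitely generated $O$-submodule of $K$ which spans $K$. The lattices form a countable union of projective varieties. We need the following case of the dimension formula for affine Springer fibers \cite{kl,bez}.

\begin{quote}\itshape
For a reduced plane curve singularity, the dimension of the space of lattices equals the $\delta$-invariant. If $x$ is a coordinate transverse to all branches, then the space of chains of lattices $\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_r\supset x\Lambda_0$ with one-dimensional quotients $\Lambda_{i-1}/\Lambda_i$ has at most this dimension.
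\end{quote}

The first space is the fiber in the affine Grassmannian of the general linear group. The second is an image of the fiber in the affine flag variety, which has the same dimension.

For a nonzero rational differential $\Omega$ on $\widetilde C$ define
\begin{gather*}
\Lambda^\vee=\{a\in K\mid\res(a\cdot\s^*a'\cdot\Omega)=0\ \text{ for all }a'\in\Lambda\},\\
\cX_\Omega=\{\Lambda\mid\mathfrak m\Lambda\subset\Lambda^\vee\subset\Lambda,\ \dim\Lambda/\Lambda^\vee=r\}.
\end{gather*}
Here $\res$ is the sum of the residues over the singular points.

\begin{lem}\label{lm:local}
We have $\dim\cX_\Omega\le\delta-nr$. If equality holds, then $\tilde h\ge h$.
\end{lem}

\begin{proof}
Let $x\in\mathfrak m$ be a transverse coordinate at $o$, extended by $1$ at the other singular points. Choosing a complete flag in $\Lambda/\Lambda^\vee$ gives a chain $\Lambda=\Lambda_0\supset\dots\supset\Lambda_r=\Lambda^\vee\supset x\Lambda_0$. The chains obtained in this way form a closed subset, of dimension $\dim\cX_\Omega+nr$, in the space of all chains. The latter has dimension at most $\delta$. This proves the inequality.

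Suppose that equality holds, and let $Z$ be an irreducible component of dimension $\delta$ of this closed subset. The connected group $A^\times$ acts on the space of all chains. It preserves $Z$, because $Z$ has the largest possible dimension. Take a chain in $Z$ and a unit $a$ of the invariant subring $A^\s$. Then
\[
a\Lambda^\vee=(a\Lambda)^\vee=a^{-1}\Lambda^\vee .
\]
The ring $A^\s$ is a product of power series rings, so the squares of its units span it. Therefore $\Lambda^\vee$, and by duality $\Lambda$, is a module over $R=A^\s O$.

The ring $R$ is free of rank two over $A^\s$. So it is a product of rings of the form $\BC[[\xi]][y]/(y^2-Q(\xi))$, and its singularities are planar. The space of $R$-lattices has dimension $\dim A/R$, and it contains a family of dimension $\delta-nr$. Hence
\begin{equation}\label{RO}
\dim R/O\le nr .
\end{equation}

Now compare $R$ with $O$ point by point. At a singular point which is not fixed by $\s$, the ring $R$ is the normalization. At a fixed point of multiplicity $\mu$, choose odd coordinates $x_1,x_2$ with $x_1$ transverse to all branches. The function $x_2/x_1$ lies in $A^\s$. So $R$ contains the ring $O[x_2/x_1]$ of the blow-up, in which $O$ has colength $\mu(\mu-1)/2$. At $o$ this colength is already at least $r(r-1)/2=nr$. By \eqref{RO}, the point $o$ is the only singular point of $C$, its multiplicity is $r$, and $R$ is the completed ring of the strict transform $\G$ along $E$.

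Each $\dot\Delta\in\cT_{n,d-1}$ vanishes at $o$ to order at least $r$, so \eqref{dif} is a section of $\omega_\G$. On $y^2=Q(\xi)$ the dualizing sheaf is generated by $d\xi/y$, and its invariant sections have the form $c(\xi)\,d\xi$. So all the differentials \eqref{dif} are holomorphic on $\widetilde C/\s$. This gives $\tilde h\ge\dim\cT_{n,d-1}=h$.
\end{proof}

\subsection{Irreducibility}

\begin{theo}\label{thm:main}
Let $\Sigma$ be any elliptic curve. The variety $\cM_{n,d}$ of full isotropic harmonic maps $\Sigma\to S^{2n}$ of area $4\pi d$, taken up to sign, is nonempty if and only if $d\ge n(n+1)$. In this case it is irreducible of complex dimension $2d$. Its generic point is given by the construction of Section~\ref{ss:inverse}, and is an immersion if $n\ge2$.
\end{theo}

\begin{proof}
The first statement follows from Theorem~\ref{thm:area}$(i)$ and Lemma~\ref{lm:inverse}.

Let $\cM'$ be an irreducible component. Let $\cB'$ be the closure of its image in $\cB$, and let $C\in\cB'$ be generic. We count the pairs $\cF'\subset\cF$ on $C$ which come from Theorem~\ref{thm:direct}.

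Embed $\cF$ in the field of rational functions on $C$, and let $\widetilde\cF=\cF\cdot\cO_{\widetilde C}$ be the line bundle that it generates on $\widetilde C$. The isomorphism of Theorem~\ref{thm:direct}$(ii)$ is multiplication by a rational differential $\Omega$. At the smooth points $\cF'=\cF=\widetilde\cF$. So $\Omega$ gives an isomorphism
\[
\widetilde\cF\otimes\s^*\widetilde\cF\simeq\omega_{\widetilde C}(T),
\]
where the divisor $T$ is supported over $P$ and the singular points. There are countably many such $T$. For each of them, the class of $\widetilde\cF$ lies in a fiber of the map $1+\s^*$ on the Picard group, of dimension $\tilde g-\tilde h$. Once $T$ and this class are fixed, we may fix the embedding of $\widetilde\cF$, and $\Omega$ is then fixed up to a constant. The pair $\cF'\subset\cF$ is now determined by the completion of $\cF$ at the singular points. By the description of $\omega_C$ in terms of residues, this completion belongs to $\cX_\Omega$.

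Since $\dim SO(V)=nr$, Lemmas~\ref{lm:inj} and \ref{lm:lower}--\ref{lm:local} give
\begin{align*}
2d\le\dim\cM'&\le\dim\cB'+nr+(\tilde g-\tilde h)+\max_\Omega\dim\cX_\Omega\\
&\le\tilde h+nr+(\tilde g-\tilde h)+(\delta-nr)=2d .
\end{align*}
So equality holds throughout. By Lemma~\ref{lm:local}, $\dim\cB'=\tilde h\ge h$, and hence $\cB'=\cB$. Thus every component has dimension $2d$ and dominates $\cB$.

It remains to consider the solutions over a generic $C\in\cB$. The multiplicity of $o$ is then $r$. For a transverse coordinate $x$, the first and the last of the modules $x\cF\subset\mathfrak m\cF\subset\cF'$ both have colength $r$ in $\cF$ at $o$. So the three modules coincide there. It follows that $\cF$ is the direct image of a torsion-free sheaf $\cL$ on $\G$, and $\cF'$ is that of $\cL(-E)$. By Theorem~\ref{thm:direct}$(i)$, $\chi(\cL)=n+1$.

If $d>m$, then $\G$ is smooth. Theorem~\ref{thm:direct}$(ii)$ gives $\cL\otimes\s^*\cL\simeq\omega_\G(E+jP)$, and the value of $\chi(\cL)$ forces $j=1$. For a ramified double cover, $\varpi^*$ is injective and the fibers of $\Nm$ are connected \cite{mumford}. So $\cL\in\Pi$, and $\Pi$ is a translate of the Prym variety. If $d=m$, then $\cB$ is a point. In this case $\cL$ lies in the compactified Jacobian of $\G$, which is irreducible \cite{aik} and contains $\Pi$ as a dense open subset.

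In both cases the data $(C,\cL)$ lie in an irreducible variety of dimension $2h+n=2d-nr$. A dense open subset of $\cM_{n,d}$ maps to this variety, and by Lemma~\ref{lm:inj} each nonempty fiber is a single $SO(V)$-orbit. Every component of $\cM_{n,d}$ dominates the variety, for dimension reasons, and is $SO(V)$-invariant. So any two components share their generic orbits and coincide.

For a generic solution, $\cL$ is therefore a generic point of $\Pi$, and Theorem~\ref{thm:direct}$(i)$ is the formula $W^\perp=\ev U_0$ of Section~\ref{ss:inverse}. The absence of branch points is a Zariski open condition, so the last statement follows from Lemma~\ref{lm:inverse}.
\end{proof}

\begin{rem}
For $d>m$ the generic solution is exactly the real solution of \cite[Section~5]{KN} built from $\G\sqcup\bar\G$. Its $2d$ parameters split as
\[
2d=h+(h+n)+n(2n+1).
\]
The three terms count the spectral curve, the class of the admissible divisor, and the orthogonal matrix.
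\end{rem}

\subsection{Example: the $O(3)$, $O(5)$ and $O(7)$ models}

For $n=1$ we recover the elliptic functions of degree $d\ge2$, which depend on $2d$ parameters. For $n=2$ the least degree is $6$, and the dimension $12$ agrees with \cite{chimo,chi}. For $n=3$ the areas of full superminimal tori in $S^6$ are $48\pi,52\pi,56\pi,\dots$, and each of them is realized by an immersion in every conformal class. For all $n\ge2$ the double covers of the Bor\r{u}vka sphere, which have the least area, are limits of immersed minimal tori with the same area and conformal type.

\end{document}
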